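\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bo}{\mathbf{o}}
\newcommand{\eps}{\epsilon}
\newcommand{\ess}{\mathrm{ess}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Spectrum of the linearized 3D Euler operator]{Essential spectrum of the linearized 3D Euler operator and failure of the spectral mapping theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

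\begin{abstract}
Let $L$ be the Euler operator linearized about a smooth steady flow on the two- or three-dimensional torus, acting on a Sobolev space of any real order. We determine the real parts of its essential spectrum and show that nonzero Lyapunov-Oseledets exponents of the flow contribute solid vertical strips to it. Unless closed streamlines fill an open set, the essential spectrum is exactly one strip. We then construct a Beltrami flow on the three-dimensional torus for which the spectral bound of $L$ in the energy space is strictly smaller than the growth bound. Hence the spectral mapping theorem fails for the linearized 3D Euler equation.
\end{abstract}

\maketitle

\section{Introduction}

Fix a smooth steady solution $u\not\equiv0$ of the incompressible Euler equations on $\T^n=\R^n/2\pi\Z^n$, $n=2,3$:
\[
\langle u,\nabla\rangle u+\nabla P=0,\qquad \dv u=0 .
\]
Infinitesimal perturbations of $u$ evolve under the group generated by
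\[
Lv=-\Pi\big(\langle u,\nabla\rangle v+Du\,v\big),
\]
where $\Pi$ is the Leray projection. The short wave method of Friedlander and Vishik \cite{FV} and of Lifschitz and Hameiri \cite{LH} attaches to $u$ a system of ordinary differential equations, the \emph{bicharacteristic amplitude system} \eqref{BAS}. Vishik \cite{V} proved that its top Lyapunov exponent is the essential growth bound of the group.

In dimension two the generator is understood as well as the group. Shvydkoy and Latushkin \cite{SL1} showed that every nonzero Lyapunov-Oseledets exponent $\lambda$ of the flow of $u$ puts the line $(m-1)\lambda+i\R$ into the essential spectrum of $L$ on the velocity space $H^m$, $m\in\Z\setminus\{1\}$. They deduced that the spectral and growth bounds coincide; for $m=0$ this is due to Latushkin and Vishik \cite{LV}. In \cite{SL2} the lines were completed to a strip. For $m=1$ see also \cite{Cox}.

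In dimension three the essential spectrum of the \emph{group} on $L^2$ is a solid annulus for all but countably many times \cite{SL3,S10}. The results on the generator are partial. Following \cite{LV}, they use the amplitude system restricted to wave vectors orthogonal to $u$. Shvydkoy \cite{S06} proved that the dynamical spectrum of the restricted system is contained in $\re\sigma_\ess(L)$, and in \cite{S10} that it is an interval if $u$ has a stagnation point. For flows with exponential stretching and \emph{sufficiently large} $|m|$, he also determined $\re\sigma_\ess(L)$ and found two lateral strips in $\sigma_\ess(L)$, see \cite{S06}. Three related questions were left open in \cite{LV,S06,S10}. Are the spectral and growth bounds equal? Does the spectral mapping theorem hold? Do the restricted and unrestricted systems have the same dynamical spectrum?

In this paper we extend the theorems of \cite{SL1,SL2} on lines and strips to dimension three and to every real $m$. We then answer all three questions in the negative, in the energy space on the standard torus.

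The counterexample rests on the following observation. Suppose that the fastest short wave instability lives on a hyperbolic closed streamline which lies in an invariant plane. In a space whose weight is singular on that plane, these waves grow more slowly, whereas eigenvalues do not depend on the weight. It remains to make the fastest waves ones whose wave vector is not orthogonal to $u$, since such waves produce no essential spectrum of $L$. The gap so obtained is akin to the resonance gap at a hyperbolic closed trajectory \cite{GS}. For an earlier, unrelated hyperbolic equation with unequal spectral and growth bounds see Renardy \cite{R}.

\section{Notation and Preliminaries}

For $m\in\R$ let $H^m$ be the Sobolev space of complex divergence free vector fields, and $L^2=H^0$. With its maximal domain, $L$ generates a strongly continuous group on $H^m$. We write $s(L)$, $\omega(L)$ and $\omega_\ess(L)$ for the spectral, growth and essential growth bounds. The set $\sigma_\ess(L)$ is the spectrum without its isolated eigenvalues of finite algebraic multiplicity. It is closed. It contains $\alpha$ if $L-\alpha$ or its adjoint tends to zero along a weakly null sequence of unit vectors.

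The flow of $u$ is $\varphi_t$, and primes on functions of time are time derivatives. The letters $c_*$ and $C$ denote small and large positive constants. A point $x$ is \emph{regular} if $u(x)\ne0$.

The bicharacteristic amplitude system is
\begin{equation}\label{BAS}
x'=u(x),\quad \xi'=-Du^\top\xi,\quad
b'=-Du\,b+2\langle Du\,b,\xi\rangle\frac{\xi}{|\xi|^2},\qquad b\perp\xi .
\end{equation}
The maps $B^m_t(x,\xi):b(0)\mapsto(|\xi(t)|/|\xi(0)|)^m\,b(t)$ form a cocycle over the induced flow on $\T^n\times\mathbb{S}^{n-1}$. It is even in $\xi$ and is generated by
\[
M(x,\xi)=\Big(2\frac{\xi\xi^\top}{|\xi|^2}-1\Big)Du-m\frac{\langle Du\,\xi,\xi\rangle}{|\xi|^2}.
\]
We use the following facts from \cite{V} and \cite[Sections 3, 4]{S06}. The operator $L$ on $H^m$ is similar to $L_m=\Pi(-\langle u,\nabla\rangle+A)$ on $L^2$, where $A$ is pseudodifferential of order zero with principal symbol $M$. For $t\in\R$,
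\begin{equation}\label{param}
e^{tL_m}f=\Pi\big[(\operatorname{Op}(B^m_t)f)\circ\varphi_{-t}\big]+K_tf,\qquad K_t\text{ compact}.
\end{equation}
Finally, $\omega_\ess(L;H^m)$ is the top Lyapunov exponent of $B^m$ over all of $\T^n\times\mathbb{S}^{n-1}$.

Since $\langle u,\xi\rangle$ is conserved, the compact set
\[
\cC=\{(x,\xi)\in\T^n\times\mathbb{S}^{n-1}:\langle u(x),\xi\rangle=0\}
\]
is invariant. Put
\[
\mu^\pm_m=\pm\lim_{t\to+\infty}t^{-1}\log\max_{\cC}\|B^m_{\pm t}\|.
\]
For a compact invariant set $Y$, the \emph{dynamical spectrum} $\Sigma(Y)$ consists of those $\lambda\in\R$ for which $e^{-\lambda t}B^m_t$ has no exponential dichotomy over $Y$. It is compact and nonempty, and the extreme points of $\Sigma(\cC)$ are $\mu_m^\pm$. Call $(x,\xi)$ a \emph{Ma\~n\'e point for $\lambda$} if, over this point, $e^{-\lambda t}B^m_t$ or the adjoint cocycle $e^{\lambda t}(B^m_t)^{-\top}$ has a nonzero trajectory bounded on $\R$. Then $\lambda\in\Sigma(Y)$ if and only if $Y$ contains a Ma\~n\'e point for $\lambda$, see \cite{SS,CL}.

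If $n=2$, then $|b||\xi|$ is conserved. If $n=3$, let $\Omega=\curl u$ and $W=\xi\times b$. Differentiation gives the known identities
\begin{equation}\label{W}
W'=Du\,W+\langle\Omega,\xi\rangle b,\qquad \langle W,\tilde b\rangle'=0,
\end{equation}
where $\tilde b$ is any other solution over the same $(x(t),\xi(t))$. Thus $\det B^0_t=|\xi(0)|/|\xi(t)|$, and the trajectories of $(B^m_t)^{-\top}$ are the vectors $|\xi|^{-m}W$.

\section{Main Results}

Call a closed streamline \emph{fibered} if its Poincar\'e map is the identity near it. If $T$ is its period, then every solution $\xi(t)\perp u$ over it is $T$-periodic. Let $\cF\subset\R$ be the closure of the set of real parts of the corresponding Floquet exponents of the $b$-equation, over all fibered streamlines. This set does not depend on $m$.

\begin{theorem}\label{T1}
For $n=2,3$ and every $m\in\R$,
\begin{itemize}
\item[\bf(a)] $\re\sigma_\ess(L;H^m)=[\mu_m^-,\mu_m^+]$;
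\item[\bf(b)] $\big([\mu_m^-,\mu_m^+]\setminus\cF\big)+i\R\subset\sigma_\ess(L;H^m)$.
\end{itemize}
In particular, $\sigma_\ess(L;H^m)=[\mu_m^-,\mu_m^+]+i\R$ if closed streamlines fill no open set. The same is true if $\mu_m^-<\mu_m^+$ and either $n=2$ or $u$ is a Beltrami field.
\end{theorem}

The next result needs no assumption on closed streamlines.

\begin{theorem}\label{T2}
Let $\lambda_1,\dots,\lambda_n$ be the Lyapunov-Oseledets exponents of $D\varphi_t$, repeated with multiplicity, for an ergodic measure. Suppose that $j\ne k$, $\lambda_j\ne0$ and $\lambda=-(m\lambda_j+\lambda_k)\neq0$. Then the closed strip between $i\R$ and $\lambda+i\R$ is contained in $\sigma_\ess(L;H^m)$.
\end{theorem}

For $n=2$ one has $\lambda=-(m-1)\lambda_j$, which recovers the lines of \cite{SL1} and the strip of \cite{SL2}. In that dimension the strip extends up to $\omega_\ess(L)$. In dimension three it need not, and eigenvalues need not make up the difference.

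\begin{theorem}\label{T3}
There are a Beltrami field $u$ on $\T^3$, given by a trigonometric polynomial, and a number $\Lambda>0$ such that
\[
\sigma(L;L^2)=\sigma(L;H^1)=\{\alpha\in\mathbb{C}:|\re\alpha|\le\Lambda\}
\]
and
\[
s(L;H^m)\le\Lambda<\omega_\ess(L;H^m)\le\omega(L;H^m)\qquad\text{for all }m\in[0,1].
\]
\end{theorem}

\begin{corollary}
For this flow and $t>0$, the spectrum of $e^{tL}$ on $L^2$ is not contained in the closure of $e^{t\sigma(L)}$. The dynamical spectrum of $B^0$ over $\cC$ is strictly smaller than over $\T^3\times\mathbb{S}^2$.
\end{corollary}

This follows by comparing spectral radii and using Theorem \ref{T1}(a). Two points are not settled here. We do not describe $\sigma_\ess(L)$ completely on the lines $\lambda+i\R$ with $\lambda\in\cF$. We also do not know whether $\sigma(L)\subset i\R$ implies $\omega(L)=0$.

\section{Proofs}

Let $\cC'$ be the closure of the part of $\cC$ that lies over regular points. It is invariant. For a stagnation point $y$ put $\cC_y=\{y\}\times\mathbb{S}^{n-1}$.

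\begin{lemma}\label{Lmeasure}
Let $n=3$ and let $\nu$ be an ergodic measure that is not a point mass. Its exponents are $\chi,0,-\chi$ with $\chi\ge0$. If $\chi>0$, then $u\times\Omega=0$ $\nu$-a.e. Whenever $u\times\Omega=0$ $\nu$-a.e., over $\nu$-a.e.\ $x$ there is a point of $\cC'$ with $|\xi(t)|=e^{\chi|t|+o(t)}$, and it is a Ma\~n\'e point for all $\lambda$ with $|\lambda|<\max\{m,1-m\}\chi$.
\end{lemma}

\begin{proof}
Almost every point is regular. By recurrence and $D\varphi_t\,u=u\circ\varphi_t$, the vector $u$ has exponent zero, and the three exponents add up to zero. So the solutions $\xi(t)\perp u$ have exponents $\pm\chi$. If $\chi>0$, no nonzero one is bounded on $\R$. Since $P+|u|^2/2$ is a first integral, its gradient $u\times\Omega$ is such a bounded solution, and it must vanish.

Now take $\xi\perp u(x)$ outside the two Oseledets lines (any $\xi\perp u(x)$ if $\chi=0$). Then $|\xi(t)|$ grows as stated and $\langle\Omega,\xi\rangle=0$, so $W=u$ solves \eqref{W}. This gives a trajectory of $B^m$ of length $|\xi|^{m-1}|u|$ and a trajectory of the adjoint cocycle of length $|\xi|^{-m}|u|$. After multiplication by $e^{\mp\lambda t}$, the first is bounded if $|\lambda|<(1-m)\chi$ and the second if $|\lambda|<m\chi$.
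\end{proof}

\begin{lemma}\label{Lconn}
$\Sigma(\cC')=\Sigma(\cC)=[\mu_m^-,\mu_m^+]$. If $y$ is a stagnation point with $\operatorname{rank}Du(y)\ge2$, then $\cC_y\subset\cC'$ and $\Sigma(\cC_y)$ is an interval.
\end{lemma}

\begin{proof}
Suppose that there is a dichotomy over $\cC$ at some $\lambda\in[\mu_m^-,\mu_m^+]$. The set $\cC$ is connected modulo $\xi\mapsto-\xi$, so the stable bundle has constant rank. This rank is neither $0$ nor $n-1$. Hence $n=3$ and the rank is one. Over a stagnation point we would get a continuous tangent line field on $\mathbb{S}^2$, which is impossible. This argument, taken from \cite{S10}, also shows that $\Sigma(\cC_y)$ is an interval.

If there is no stagnation point, take an ergodic measure on the set where $P+|u|^2/2$ is maximal, and apply Lemma \ref{Lmeasure}. Over the point found there, $B^m$ preserves the line spanned by $u\times\xi$, and $\langle b,u\rangle$ is constant by \eqref{W}. So the cocycle is triangular, with diagonal entries comparable to $|\xi|^{m-1}$ and $|\xi|^m$. Its forward exponents are $(m-1)\chi$ and $m\chi$, and a dichotomy of rank one forces $(m-1)\chi<\lambda<m\chi$. But then the point is a Ma\~n\'e point for $\lambda$, a contradiction.

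Let $y$ be a stagnation point. If $\operatorname{rank}Du(y)\ge2$, then for each $\xi$ there is $v$ with $0\ne Du(y)v\perp\xi$. Approaching $y$ in the direction $v$ shows that $(y,\xi)\in\cC'$. If the rank is at most one, then $Du(y)b=kb_2e_1$ in suitable orthonormal coordinates. In this case $|\xi(t)|$ is bounded below and grows at most linearly, $|\xi|^2b_2$ is constant, and $|b'|\le3|kb_2|$. So $B^m_t$ and its inverse grow polynomially, and $\cC_y$ has no Ma\~n\'e point for $\lambda\ne0$. Thus $\Sigma(\cC)\setminus\{0\}\subset\Sigma(\cC')\subset\Sigma(\cC)$. As $\Sigma(\cC')$ is closed and nonempty, it is the whole interval.
\end{proof}

The next lemma uses approximate eigenfunctions in thin stream tubes, as in \cite{LV,SL1}.

\begin{lemma}\label{Lline}
Let $(x_0,\xi_0)\in\cC'$ be a Ma\~n\'e point for $\lambda$. Then either $\lambda+i\R\subset\sigma_\ess(L;H^m)$, or else $(x(t),\xi(t))$ is periodic in $\T^n\times\R^n$, $\lambda\in\cF$, and $\sigma_\ess(L;H^m)$ meets $\lambda+i\R$.
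\end{lemma}

\begin{proof}
Consider a solution $(x(t),\xi(t))$, $t\in I$, with $\xi\perp u\ne0$. Assume that $I$ is a compact interval on which $x(t)$ is injective, or that $I=\R/T\Z$ parametrizes a fibered streamline. In both cases, functions on a small transversal disc extend to first integrals in a tube around the orbit. Choose a first integral $\vartheta$ with $\nabla\vartheta(x(t))=\xi(t)$, and a cut-off $\psi$ which is also a first integral. Let $\beta(t)\perp\xi(t)$ be smooth and zero near the endpoints of $I$, if any. Extend it to the tube so that $\beta\perp\nabla\vartheta$, and put $f=\Pi(\psi\beta e^{iR\vartheta})$.

As $R\to\infty$, $f$ tends weakly to zero and equals $(\psi\beta+R^{-1}\beta_1)e^{iR\vartheta}$ up to $O(R^{-1})$ in $H^1$, with $\beta_1$ smooth. Since $\langle u,\nabla\vartheta\rangle=0$, we have in $L^2$
\[
(L_m-\alpha)f=\psi\,\pi\big(-\langle u,\nabla\rangle\beta+(M-\alpha)\beta\big)e^{iR\vartheta}+o(1),
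\]
where $\pi$ is the orthogonal projection onto $\nabla\vartheta^\perp$. Now shrink the support of $\psi$ and use that $\varphi_t$ preserves volume. We see that $\alpha\in\sigma_\ess$ if the orbit and $\beta$ can be chosen to make
\begin{equation}\label{ratio}
\int_I\big|\pi\big(\beta'-(M-\alpha)\beta\big)\big|^2dt\Big/\int_I|\beta|^2dt
\end{equation}
arbitrarily small. Working with $L_m^*$ gives the same conclusion with $\beta'+(M^\top-\bar\alpha)\beta$ in the numerator.

Take $(x_j,\xi_j)\in\cC$ tending to $(x_0,\xi_0)$, with $x_j$ regular. After moving these points slightly, we may assume that $x_j$ has prime period greater than $j$ (possibly infinite) or lies on a fibered streamline. Indeed, if all periods near $x_j$ are at most $j$, pick a point whose period exceeds $2/3$ of their supremum. All orbits close to it then close up after one turn. Periods are bounded below \cite{Y}, so along a subsequence one of two cases occurs.

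In the first case the periods tend to infinity. Let $e^{-\lambda t}B^m_t(x_0,\xi_0)b_0$ be the bounded trajectory; the adjoint case is the same. For $\re\alpha=\lambda$, $b_j\to b_0$ with $b_j\perp\xi_j$, and a smooth cut-off $\gamma$ equal to $1$ near zero, take
\[
\beta(t)=\gamma(t/N)\,e^{-\alpha t}B^m_t(x_j,\xi_j)b_j .
\]
The limit of \eqref{ratio} as $j\to\infty$ is $O(1/N)$. Hence $\lambda+i\R\subset\sigma_\ess$.

In the second case the streamlines are fibered, with periods $T_j\to T\in(0,\infty)$. Then the orbit of $(x_0,\xi_0)$ is $T$-periodic, and $B^m_T(x_0,\xi_0)$ has an eigenvalue $e^{\alpha T}$ with $\re\alpha=\lambda$. So $B^m_{T_j}(x_j,\xi_j)$ has an eigenvalue $e^{\alpha_jT_j}$ with $\alpha_j\to\alpha$. The periodic factor of the corresponding Floquet solution makes \eqref{ratio} vanish for $\alpha_j$. Hence $\alpha\in\sigma_\ess$ and $\lambda\in\cF$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
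Lemmas \ref{Lconn} and \ref{Lline} give (b) and the inclusion ``$\supset$'' in (a). Conversely, let $f_j$ be weakly null unit vectors with $(L_m-\alpha)f_j\to0$. Pass to a subsequence that has a microlocal defect measure \cite{G}. The functions $\langle u,\nabla\rangle f_j$ are bounded in $L^2$, so this measure is supported in $\cC$. It is polarized in $\xi^\perp$ because $\dv f_j=0$. By \eqref{param},
\[
e^{t\re\alpha}=\lim_j\|e^{tL_m}f_j\|\le\max_{\cC}\|B^m_t\|,\qquad t\in\R,
\]
that is, $\re\alpha\in[\mu_m^-,\mu_m^+]$. So $L-\alpha$ is semi-Fredholm in both open half-planes outside the strip. Each of them contains resolvent points. Therefore the index is zero there, and the spectrum there consists of isolated eigenvalues of finite algebraic multiplicity \cite[IV.5]{K}. This proves (a).

If closed streamlines fill no open set, then $\cF=\emptyset$. If $n=2$, then $\cF\subset\{0\}$ since $|b||\xi|$ is constant. For a Beltrami field, $W'=Du\,W$ over $\cC$, and $D\varphi_T$ is unipotent on a fibered streamline, so again $\cF\subset\{0\}$. It remains to use that $\sigma_\ess$ is closed.
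\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Suppose that the measure is not a point mass. Then $n=3$, since for $n=2$ both exponents would vanish. Also $|\lambda|\le\max\{m,1-m\}\chi$ with $\chi>0$. The Ma\~n\'e point of Lemma \ref{Lmeasure} is not periodic, so Lemma \ref{Lline} applies.

Now let the measure sit at a stagnation point $y$. The matrix $Du(y)^2=-D^2P(y)$ is symmetric, so each eigenvalue of $Du(y)$ is real or purely imaginary. The trace is zero and $\lambda_j\ne0$, so all are real and the rank is at least two. If $Du(y)^\top\xi=\lambda_j\xi$, then $\xi(t)=e^{-\lambda_jt}\xi$ and $b'=-Du(y)b$ on $\xi^\perp$. Hence the interval $\Sigma(\cC_y)$ contains all the numbers $-(m\lambda_j+\lambda_k)$, $j\neq k$, and also their mean, which is zero. Periodic solutions $\xi(t)$ lie in the kernel of $Du(y)^\top$, which is at most a line. They are Ma\~n\'e points for only finitely many values. Lemma \ref{Lline} and the closedness of $\sigma_\ess$ finish the proof.
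\end{proof}

We now prepare the proof of Theorem \ref{T3}. By scaling, we may work on $\R^3/\ell\Z^3$ with any $\ell\in2\pi\mathbb{N}$. We write $x=(x_1,y,z)$ and $J(V_2,V_3)=(V_3,-V_2)$.

\subsection*{Beltrami fields with invariant planes}
There are infinitely many odd $a>0$ such that $a^2+(a+1)^2=\kappa^2$ with $\kappa\in\mathbb{N}$. They are $3,119,4059,\dots$, coming from the Pell equation $(2a+1)^2-2\kappa^2=-1$. Put $a_1=a$, $a_2=a+1$ and $S=2a_1a_2$. If $\Delta\phi=(k^2-\kappa^2)\phi$ on the $(y,z)$-plane and $k\in\{a_1,a_2,\kappa\}$, set
\[
u[\phi]=\Big(\frac{\kappa^2-k^2}{k}\,\phi\sin kx_1,\ \ \nabla\phi\cos kx_1+\frac\kappa k\,J\nabla\phi\sin kx_1\Big).
\]
Extend this by linearity to all sums of a linear function and a trigonometric polynomial with frequencies of length $a_1$ or $a_2$. One checks that $\curl u=\kappa u$, so $u=u[\phi]$ is a steady Euler flow. It is tangent to the planes $x_1\in\pi\Z$. On $x_1=0$ it equals $V=\nabla\phi$, and
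\begin{equation}\label{Du}
Du=\begin{pmatrix}-d&0\\ \kappa JV&\cH\end{pmatrix},\qquad \cH=D^2\phi,\quad d=\Delta\phi .
\end{equation}
Our basic potential is $F(y)=-\frac{a_1}{a_2}\cos a_2y-\frac{a_2}{a_1}\cos a_1y$, with
\[
F''=a_1a_2(\cos a_1y+\cos a_2y)=S\cos\big((a+\tfrac12)y\big)\cos(y/2).
\]
Note that $\min F''>-S$.

The function $j=u_1/\sin x_1$ is smooth. It is the derivative of $\log|\tan(x_1/2)|$ along the flow. For $0<\theta\le1/8$ define
\[
\cN(u)=\sup_{x,\,|e|=1}\Big\{-\langle Du\,e,e\rangle+\theta\Big(j+\frac S2+\frac{2C_0^2}{S}\,|(Du+S)e|^2\Big)\Big\},
\]
where $C_0$ is the constant in the next lemma. The functional $\cN$ is convex, locally Lipschitz in $C^1$, and invariant under rotations and translations of the $(y,z)$-plane.

\begin{lemma}\label{Lweight}
There is an absolute constant $C_0$ with the following property. If $u=u[\phi]$ is $\ell$-periodic, then every eigenvalue $\alpha$ of $L$ on $H^{1/2}$ satisfies $\re\alpha\le\cN(u)$.
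\end{lemma}

\begin{proof}
Let $w=|\tan(x_1/2)|^\theta$ and $T_\theta=w(1-\Pi)w^{-1}$. The entries of $\Pi$ are Calder\'on--Zygmund operators. They are bounded in $L^2$ with any $A_2$ weight, with a bound depending only on the $A_2$ constant \cite{CF}, and by scaling not on $\ell$. The weights $|\tan(x_1/2)|^t$, $|t|\le1/2$, have uniformly bounded $A_2$ constants. So $T_\theta$ is holomorphic and uniformly bounded for complex $|\theta|<1/4$. As in \cite{CRW}, Cauchy's estimate gives $\|T_{-\theta}-T_\theta\|\le C_0\theta$ for $0<\theta\le1/8$.

The Lie bracket of $u$ and $v$ is divergence free, so the equation $Lv=\alpha v$ reads
\[
\alpha v=-\langle u,\nabla\rangle v-Du\,v+2(1-\Pi)(Du+S)v .
\]
Since $H^{1/2}\subset L^3$ and $w\in L^6$, the field $f=wv$ is square integrable. It belongs to the domain of the skew-adjoint operator $\langle u,\nabla\rangle$, and
\[
\alpha f=-\langle u,\nabla\rangle f+\theta jf-Du\,f+2T_\theta g,\qquad g=(Du+S)f .
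\]
We have $T_\theta^*=T_{-\theta}$ and $T_\theta f=0$. Therefore
\[
2|\langle T_\theta g,f\rangle|=2|\langle g,(T_{-\theta}-T_\theta)f\rangle|\le\theta\Big(\frac S2\|f\|^2+\frac{2C_0^2}S\|g\|^2\Big).
\]
Pair the equation with $f$ and take real parts.
\end{proof}

\begin{lemma}\label{Lbase}
If $a$ is large and $\theta=\kappa^{-3}$, then $\cN(u[F])<S$.
\end{lemma}

This is proved in Appendix 1. We fix such $a$ and $\theta$.

\subsection*{The flow}
Four more parameters $\delta,\eps,\rho,\eta$ will be chosen small, in this order. Unless stated otherwise, constants may depend on $a$ and $\delta$, but not on $\eps$ or $\rho$. Let $G(y,z)$ be the trigonometric polynomial, odd in $z$, with
\[
G_z=-\cos\frac{4ay}5\cos\frac{3az}5-\delta\sum_k\cos\langle k,(y,z)\rangle .
\]
Here $k$ runs over the eight vectors $\frac{a_i}5(3,\pm4)$, $\frac{a_i}5(4,\pm3)$, $i=1,2$. They generate $\frac15\Z^2$. So $G_z$ attains its minimum exactly on $10\pi\Z^2$, and the minimum is nondegenerate. For a large even $N$ put
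\[
\eps^2=\frac{2N}{N^2+1},\qquad \bn=\Big(\eps^2,\frac{N^2-1}{N^2+1}\Big),\qquad\Phi=F+\eps G,
\]
and $\ell=10\pi(N^2+1)\asymp\eps^{-4}$. The vector $\bn$ has length one, and $\eps^{-1}\partial_\bn\Phi=G_z+O(\eps)$ in $C^2$. Hence $\partial_\bn\Phi$ has a unique minimum point $\bo=O(\eps)$ modulo $10\pi\Z^2$, uniformly nondegenerate after division by $\eps$. Define
\begin{equation}\label{phi}
\phi(y,z)=\frac12\sum_\pm\Phi(\bo+z\bn\pm yJ\bn)+\big(\rho-\partial_\bn\Phi(\bo)\big)z+\eta y
\end{equation}
and $u=u[\phi]$, where $0<\rho\le\eps^{13}$ and $|\eta|\le\eps$. The field $u$ is $\ell$-periodic. Up to $O(\eps)$ in $C^1$, it is the mean of two rotated translates of $u[F]$. By convexity,
\begin{equation}\label{Nu}
\cN(u)\le\cN(u[F])+O(\eps).
\end{equation}
If $k$ is a frequency of $u$, then $\ell k/2\pi$ is an integer vector of odd length, so the sum of its entries is odd. Thus
\begin{equation}\label{rev}
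u\big(x+\tfrac\ell2(1,1,1)\big)=-u(x).
\end{equation}
Since $\ell/2$ is an odd multiple of $\pi$, the flow on each invariant plane is a copy of the flow of $V$ or of $-V$.

Put $r=r_++r_-$, where $r_\pm=\dist(z\bn\pm yJ\bn,10\pi\Z^2)$. Then
\begin{equation}\label{V3}
V_3-\rho\asymp\eps r^2 .
\end{equation}
In particular $V$ has no zeros. The set $\Gamma=\{r=0\}$ is a lattice of periods of $V$. For $\eta=0$ the axis $y=0$ is a closed orbit. It slows down at the points of $\Gamma$, where $d$ is close to $S$. The next lemma is proved in Appendix 2.

\begin{lemma}\label{Lmax}
If $\eps,\rho,\eta$ are successively chosen small, the axis continues to a closed orbit $\gamma_\eta$ of $V$. The time average $\Lambda$ of $d$ over $\gamma_\eta$ is $S+O(\eps)$, and $|\int d\,d\nu|\le\Lambda$ for every $V$-invariant probability measure $\nu$.
\end{lemma}

\subsection*{The amplitude equation over $\gamma_\eta$}
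Write $\xi=(\xi_1,\zeta)$ and $b=(b_1,b_h)$. By \eqref{Du},
\[
\zeta'=-\cH\zeta,\qquad \xi_1'=d\,\xi_1-\kappa\langle JV,\zeta\rangle .
\]
As $\Lambda\ne0$, there is a unique periodic solution with $\langle V,\zeta\rangle=1$. It does not lie over $\cC$, and $\langle\Omega,\xi\rangle=\kappa$. On $\xi^\perp$ we use the coordinates $X=|\xi|^2b_1/|\zeta|^2$ and $W_1=-\langle J\zeta,b_h\rangle$, the first component of $W$. From \eqref{BAS} and $b\perp\xi$,
\begin{align*}
(|\xi|^2b_1)'&=d\,|\xi|^2b_1+2\langle\cH\zeta,\xi_1b_h-b_1\zeta\rangle,\\
\xi_1b_h-b_1\zeta&=-X\zeta-\xi_1W_1J\zeta/|\zeta|^2 .
\end{align*}
Together with \eqref{W} this gives
\begin{equation}\label{XW}
X'=d\,X+\mathsf{A}W_1,\qquad W_1'=-d\,W_1+\mathsf{B}X,
\end{equation}
where $\mathsf{A}=-2\xi_1\langle\cH\zeta,J\zeta\rangle/|\zeta|^4$ and $\mathsf{B}=\kappa|\zeta|^2/|\xi|^2$.

We expand in $\eta$. On the axis, for $\eta=0$, let $T$ be the period and put
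\[
v=\phi_z,\quad c=\phi_{yy},\quad g=\phi_{zz}=v'/v,\quad f=c-g,\quad\text{so that } d=c+g .
\]
To first order in $\eta$ we have $y=\eta\tilde y$, $V=v(\eta q,1)$, $\phi_{yz}=\eta h$, $\zeta=(\eta p,1)/v$ and $\xi_1=\eta\tilde\xi$. Here $h=c_z\tilde y$, and the other functions are the $T$-periodic solutions of
\begin{equation}\label{lin}
\tilde y'=c\tilde y+1,\quad q'=fq+h,\quad p'=-fp-h,\quad \tilde\xi'=d\,\tilde\xi-\kappa(p-q).
\end{equation}
Then $\langle\cH\zeta,J\zeta\rangle=-\eta p'/v^2+o(\eta)$, and so $\mathsf{A}=2\eta^2v^2\tilde\xi p'+o(\eta^2)$.

The ratio $K_\eta=W_1/X$ obeys $K_\eta'=-2dK_\eta+\mathsf{B}-\mathsf{A}K_\eta^2$. For small $\eta$ this equation has a periodic solution close to the periodic solution $K>0$ of $K'=-2dK+\kappa$. Hence \eqref{XW} has a real Floquet exponent $\mu$ equal to the time average of $d+\mathsf{A}K_\eta$, and
\begin{equation}\label{mu}
\mu-\Lambda=\frac{\eta^2}{T}\,Q+o(\eta^2),\qquad Q=\int_0^T2Kv^2\tilde\xi p'\,dt .
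\end{equation}
Integrating $(Kv^2\tilde\xi p)'$ over the period and using \eqref{lin}, we obtain
\begin{equation}\label{Q}
Q=\int_0^T\big(\kappa Kp^2-\kappa Kpq-K\tilde\xi h-\kappa\tilde\xi p\big)v^2dt .
\end{equation}
The axis crosses long stretches on which $c<0$. They make the first term in \eqref{Q} exponentially larger than the others, as is shown in Appendix 3.

\begin{lemma}\label{LQ}
If $\delta$ is small, then $Q>0$ for all small $\eps$ and all $0<\rho\le\eps^{13}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T3}]
Choose $\delta,\eps,\rho$ and $\eta\ne0$ according to Lemmas \ref{Lmax} and \ref{LQ}. By \eqref{mu}, \eqref{Nu} and Lemma \ref{Lbase}, we may assume that
\[
\cN(u)<\Lambda<\mu .
\]
The wave vector over $\gamma_\eta$ is periodic, so $\omega_\ess(L;H^m)\ge\mu$ for every $m$.

We claim that all Lyapunov-Oseledets exponents of $D\varphi_t$ lie in $[-\Lambda,\Lambda]$. By \eqref{Du}, an ergodic measure on the plane $x_1=0$ has the exponents $0,\pm\int d\,d\nu$, and Lemma \ref{Lmax} applies. The other invariant planes are covered by \eqref{rev}. If an ergodic measure gives no mass to these planes, then $j$ has mean zero, by recurrence of $\log|\tan(x_1/2)|$. Since
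\[
(\log|\xi|)'=-\langle Du\,\xi,\xi\rangle/|\xi|^2\le\cN(u)-\theta j,
\]
all its exponents are at least $-\cN(u)$. By \eqref{rev} they are also at most $\cN(u)$. This proves the claim. Consequently $\max_x\|D\varphi_{\pm t}\|\le e^{\Lambda t+o(t)}$, see \cite[Thm.~8.15]{CL}.

Over $\cC$ we have $W'=Du\,W$. The two identities \eqref{W} thus give $\|B^1_t\|\le\|D\varphi_t\|$ and $\|B^0_t\|\le\|(D\varphi_t)^{-1}\|$. Hence $\mu_m^+\le\Lambda$ for $0\le m\le1$. Let $\re\alpha>\Lambda$. By Theorem \ref{T1}, $L-\alpha$ is Fredholm of index zero on these spaces. By Lemma \ref{Lweight} it is injective, hence invertible, for $m\ge1/2$. For $m<1/2$ its range is closed and contains $H^{1/2}$, so it is invertible again.

By \eqref{rev}, $L$ is similar to $-L$. Thus $\sigma(L;H^m)\subset\{|\re\alpha|\le\Lambda\}$ for $0\le m\le1$. For $m=0,1$ the opposite inclusion is Theorem \ref{T2}, applied to $\gamma_\eta$.
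\end{proof}

\section*{Appendixes}

\begin{proof}[{\bf 1.} Proof of Lemma \ref{Lbase}]
We have $u=u[F]=(-\partial_y\psi,\partial_1\psi,-\kappa\psi)$, where
\[
\psi=\sin a_1x_1\sin a_2y+\sin a_2x_1\sin a_1y=\tfrac12\sum_k\varsigma_k\cos\langle k,x\rangle .
\]
Here $k$ runs over $(a_1,\pm a_2,0)$ and $(a_2,\pm a_1,0)$, and $\varsigma_k=\mp1$. For a unit vector $e$ put $t_k=\langle e,k\rangle/\kappa$ and $n_k=(e_1k_2-e_2k_1)/\kappa$. Then
\[
-\langle Du\,e,e\rangle=\frac{\kappa^2}2\sum_k\langle A_k,\Theta_k\rangle,
\]
where $A_k=-\varsigma_kt_k(n_k,e_3)$ and $\Theta_k=(\cos\langle k,x\rangle,\sin\langle k,x\rangle)$. Note that $|A_k|^2=t_k^2-t_k^4$.

Let $\varepsilon=(a_2^2-a_1^2)/\kappa^2\asymp1/\kappa$ and $\sigma=e_1^2+e_2^2$. Then $\sum t_k^2=2\sigma$, and
\[
\sum t_k^4=2\kappa^{-4}\big[(a_1^4+a_2^4)(e_1^4+e_2^4)+12a_1^2a_2^2e_1^2e_2^2\big]\ge(1+\varepsilon^2)\sigma^2 .
\]
Hence $\sum|A_k|^2\le R^2$ with $R=(1+\varepsilon^2)^{-1/2}$, and
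\begin{equation}\label{sos}
\sum_k\big|A_k-\tfrac R2\Theta_k\big|^2\le2R\big(R+\kappa^{-2}\langle Du\,e,e\rangle\big).
\end{equation}
Since $S=\kappa^2(1-\varepsilon^2)^{1/2}$, we have $\kappa^2R=S(1+O(\kappa^{-4}))$. By \eqref{sos}, this is an upper bound for $-\langle Du\,e,e\rangle$.

Suppose that $\cN(u)\ge S$ along a sequence $a\to\infty$, and let $(x,e)$ realize the supremum. We have $|j|\le S$ and $|Du|\le CS$, so $-\langle Du\,e,e\rangle\ge S(1-O(\kappa^{-3}))$. By \eqref{sos}, $A_k=\frac R2\Theta_k+o(1/\kappa)$. In particular $t_k^2\to1/2$ for all $k$, whence $e_3\to0$ and $n_k^2\to1/2$.

The derivative of $(t_kn_k,t_ke_3)$ with respect to the polar angle of $k$ is $\pm(n_k^2-t_k^2,n_ke_3)$, which is $o(1)$. The vectors $k=(a_1,\pm a_2,0)$ and $k'=(a_2,\pm a_1,0)$ form an angle $O(1/\kappa)$. So $A_k-A_{k'}=o(1/\kappa)$, and therefore $\Theta_k-\Theta_{k'}=o(1/\kappa)$. This means that $x_1\pm y=o(1/\kappa)$ modulo $2\pi$.

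Thus $(x_1,y)$ lies within $o(1/\kappa)$ of $(0,0)$ or $(\pi,\pi)$, modulo $2\pi$. There $Du/S=\pm\operatorname{diag}(-1,1,0)+o(1)$ and $j/S\to-1$. Since $-\langle Du\,e,e\rangle/S\to1$, we get $(Du+S)e=o(S)$. Hence
\[
\cN(u)\le S\big(1+O(\kappa^{-4})\big)+\kappa^{-3}S\big(-\tfrac12+o(1)\big)<S,
\]
a contradiction.
\end{proof}

\begin{proof}[{\bf 2.} Proof of Lemma \ref{Lmax}]
First let $\eta=0$, and put $d_0=d(0,0)=S+O(\eps)$. Fix $c_1>0$ such that $F''\ge3S/4$ on $[-c_1,c_1]$. Call $z$ \emph{slow} if $\dist(\eps^2z,10\pi\Z)\le c_1$, and \emph{fast} otherwise. Let $U$ be the open $\eps^6$-neighborhood of $\Gamma$.

An orbit that meets $U$ converges backward in time to a $\Gamma$-translate of the axis. Indeed, we may start it near the origin. In the strip $|y|\le\eps^6$ we have $(\log|y|)'=F''(\eps^2z)+O(\eps)$, which exceeds $S/2$ for slow $z$. By \eqref{V3}, crossing $-2\eps^6\le z\le-\eps^6$ takes time at least $c_*\eps^{-7}$, and backward in time it lowers $\log|y|$ by $c_*\eps^{-7}$. For fast $z$ we have $V_3\asymp\eps$, so one turn around the torus raises $\log|y|$ by at most $C\ell/\eps\le C\eps^{-5}$. Hence $y\to0$.

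Now consider an orbit that avoids $U$. The lattices $\{r_\pm=0\}$ lie in $\frac{10\pi}{N^2+1}\Z^2$, so $r\ge\eps^6$ outside $U$. The first coordinates of $z\bn\pm yJ\bn$ add up to $2\eps^2z$, so also $r\ge\dist(2\eps^2z,10\pi\Z)$. Since $F''(y)\le S-c_*\dist(y,2\pi\Z)^2$ and $\bo=O(\eps)$, \eqref{phi} gives
\[
d-d_0\le C\eps r-c_*\dist(2\eps^2z,2\pi\Z)^2 .
\]
By \eqref{V3}, outside $U$,
\[
\frac{d-d_0}{V_3}\le\frac{C}{\max\{\eps^6,\dist(2\eps^2z,10\pi\Z)\}}-\frac{c_*}{\eps}\dist(2\eps^2z,2\pi\Z)^2 .
\]
The mean of the right side in $z$ is at most $C\log(1/\eps)-c_*/\eps<-1$. Also $dz/dt=V_3\ge c_*\eps^{13}$. Hence the time average of $d$ along the orbit is at most $d_0-c_*\eps^{13}$, uniformly in $\rho$.

As $\rho\to0$, the invariant measure on the axis concentrates on $\Gamma$, by \eqref{V3}. So its average of $d$ tends to $d_0$. For small $\rho$, the translates of the axis therefore carry the only ergodic measures that maximize $\int d\,d\nu$. They are hyperbolic repelling orbits and persist for small $\eta$.

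As $\eta\to0$, maximizing ergodic measures accumulate only on maximizing measures for $\eta=0$. So for small $\eta$ they charge the backward basin of a translate of $\gamma_\eta$, and are carried by that translate. Thus $\int d\,d\nu\le\Lambda$ for all $\nu$. Finally, $d\ge\min F''-O(\eps)>-\Lambda$.
\end{proof}

\begin{proof}[{\bf 3.} Proof of Lemma \ref{LQ}]
On the axis put $(Y,Z)=\bo+z\bn$. With the derivatives of $F$ and $G$ taken at $(Y,Z)$,
\begin{equation}\label{axis}
\begin{gathered}
v=\eps(G_z-\min G_z)+O(\eps^2),\qquad g=\eps G_{zz}+O(\eps^3),\\
c=F''+\eps G_{yy}+O(\eps^3).
\end{gathered}
\end{equation}

\emph{Step 1: the exponential scale.} A fast stretch of the axis takes time $\asymp\eps^{-3}$. On a slow stretch $c\ge S/2$. By \eqref{V3}, a $z$-interval of length $11\pi$ on which $\dist(\eps^2z,10\pi\Z)\asymp\tau\in[\eps,c_1]$ takes time at least $c_*/(\eps\tau)$. Summing, we see that a slow stretch takes time at least $c_*\eps^{-3}\log(1/\eps)$. Define
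\[
\sD^-(t)=\max_{t'\le t}\int_{t'}^t(\sqrt\eps-c),\qquad
\sD^+(t)=\max_{t'\ge t}\int_t^{t'}(\sqrt\eps-c),
\]
and $\sD=\max\sD^-$. Then $\sD^-+\sD^+\le\sD$. Each slow stretch outweighs a fast one, so an interval realizing $\sD$ lies in a single fast stretch. As $F''$ takes negative values, $\sD\asymp\eps^{-3}$. Let $[t_1,t_2]$ maximize $\int_{t_1}^{t_2}(-c)$. This maximum is $\sD-o(\sD)$. Moreover $c=0$ and $v\asymp\eps$ at $t_1$ and $t_2$.

Write $A\preceq B$ if $A\le e^{o(\sD)}B$ as $\eps\to0$, uniformly in $t$ and $\rho$. Powers of $\eps$ are absorbed by this notation.

\emph{Step 2: the error terms.} Each of $c,d,f,c-2g$ is at least $(c-\sqrt\eps)+\eps$. Solve for $K$ and $p$ by integrating from $-\infty$, and for $\tilde y$, $q$, $\tilde\xi$ by integrating from $+\infty$. This gives, in turn,
\begin{gather*}
K\preceq e^{2\sD^-},\qquad |\tilde y|+|h|+|q|\preceq e^{\sD^+},\\
|p|\preceq e^{\sD^-+\sD},\qquad|\tilde\xi|\preceq e^{\sD^++2\sD}.
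\end{gather*}
Since $\int_0^Tv^2dt\le C\ell$, the last three terms in \eqref{Q} are $\preceq e^{4\sD}$ in absolute value.

Let $E(t)=\exp\int_{t_2}^tc$, so that $E(t_1)=e^{\sD-o(\sD)}$. We have
\[
K(t)=\kappa(Ev)^{-2}(t)\int_{-\infty}^t(Ev)^2,
\]
and so $K\succeq e^{2\sD}$ on $[t_2,t_2+1]$. We shall prove that
\begin{equation}\label{plow}
|p(t_2)|\succeq e^{2\sD}.
\end{equation}
As $|h|\preceq e^{\sD}$, this bound persists on $[t_2,t_2+1]$. The first term in \eqref{Q} is then $\succeq e^{6\sD}$, and the lemma follows.

\emph{Step 3: a formula for $p(t_2)$.} Put $\Psi=E/v$ and $I(t)=\int_t^\infty E^{-1}$. Then $\tilde y=-EI$ and $\Psi'=f\Psi$. From \eqref{lin} and $c_z=c'/v$ we get $(\Psi p)'=c'\Psi^2I$. Integrate by parts and use $c(t_2)=0$:
\[
\frac{p(t_2)}{v(t_2)}=-2\mathcal{J}+\int_{-\infty}^{t_2}\frac{cE}{v^2}\,dt,\qquad
\mathcal{J}=\int_{-\infty}^{t_2}cf\,\Psi^2I\,dt .
\]
Since $(\log(E/v^2))'=c-2g$, the last integral in the first formula is $\preceq e^{\sD}$ in absolute value. It remains to show that $\mathcal{J}\succeq e^{2\sD}$.

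By \eqref{axis} there is $C_1$, independent of $\delta$, such that $cf\ge0$ and $cF''>0$ wherever $|F''(Y)|>C_1\eps$. Call the time intervals on which $|F''(Y)|\le C_1\eps$ \emph{windows}. On a window, $v\asymp\eps$ and $\int|c|\,dt=o(\sD)$. Between consecutive windows, $\int|c|\,dt\ge c_*\sD$. Call a window \emph{descending} if $F''>0$ just before it.

The zeros of $F''$ are $Y_1=(2l+1)\pi/(2a+1)$, $l\in\Z$. They are simple unless $Y_1\in\pi+2\pi\Z$. In the latter case $F''<0$ on both sides, because $a$ is odd. So a descending window surrounds a simple zero with $F'''(Y_1)<0$. By maximality, $t_1$ lies in a descending window and $t_2$ lies in a window that is not descending.

On a window that is not descending, $E$ is smaller by a factor $e^{-c_*\sD}$ than on the unit time interval following the previous window. Also $\Psi^2I=E|\tilde y|/v^2$, $|\tilde y|\preceq e^{\sD}$ and $\int_{-\infty}^{t_2}E\preceq e^{\sD}$. So the total contribution of these windows to $\mathcal{J}$ is $\preceq e^{(2-c_*)\sD}$ in absolute value. On the other hand, $I(t_1)\ge\int_{t_2}^{t_2+1}E^{-1}\ge c_*$, so $(\Psi^2I)(t_1)\succeq e^{2\sD}$. Thus \eqref{plow} follows once we show that each descending window $\mathcal{W}$ satisfies
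\begin{equation}\label{window}
\int_{\mathcal{W}}cf\,\Psi^2I\,dt\ge c_*\eps\max_{\mathcal{W}}\Psi^2I .
\end{equation}

\emph{Step 4: a descending window.} The function $I$ is constant on $\mathcal{W}$ up to a factor $1+o(1)$, because the stretch with $c<0$ that follows $\mathcal{W}$ contributes exponentially more to $I$ than $\mathcal{W}$ does. So we may omit $I$ in \eqref{window}. Put
\[
\tau=\frac{Y-Y_1}{\eps},\quad k=-F'''(Y_1)>0,\quad \bar v(Z)=1-\cos\frac{4aY_1}5\cos\frac{3aZ}5 .
\]
Since $2a+1$ is coprime to $8a$ and does not divide $2l+1$, the number $4aY_1/5$ is not a multiple of $\pi/2$. Hence $\bar v$ is positive and not constant.

The part of $G$ that does not involve $\delta$ satisfies $G_{yy}=\beta G_{zz}$ with $\beta=16/9$. On $\mathcal{W}$, the variable $\tau$ is bounded, $d\tau/dz=\eps$, and \eqref{axis} gives
\[
\frac v\eps=\bar v+O(\delta),\qquad\frac g\eps=\bar v_Z+O(\delta),\qquad\frac c\eps=\beta\bar v_Z-k\tau+O(\delta).
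\]
Here and below the constants in $O(\cdot)$ depend only on $a$, provided $\eps$ is small in terms of $\delta$. For $E_0=Ev^{-\beta}$ we obtain
\begin{equation}\label{E0}
\partial_z\log E_0=\frac{c-\beta g}{v}=\frac{-k\tau+O(\delta)}{\bar v+O(\delta)} .
\end{equation}
Let $\mathcal{W}_0\subset\mathcal{W}$ consist of the whole periods of $\bar v$ that meet $|\tau|\le\sqrt\delta$. On each of them $\log E_0$ varies by $O(\sqrt\delta)$, and $cf/\eps^2=\beta(\beta-1)\bar v_Z^2+O(\sqrt\delta)$. The integral of $cf\Psi^2dt=cfE_0^2v^{2\beta-3}dz$ over such a period is therefore
\[
\eps^{2\beta-1}(\max E_0)^2\Big(\beta(\beta-1)\int\bar v_Z^2\,\bar v^{2\beta-3}dZ+O(\sqrt\delta)\Big).
\]
Fix $\delta$ so small that the last factor is positive and that the numerator in \eqref{E0} is comparable to $-k\tau$ for $|\tau|\ge\sqrt\delta/2$. Only finitely many $Y_1$ modulo $10\pi$ need to be considered. Then each period in $\mathcal{W}_0$ contributes at least $c_*\eps$ times the maximum of $\Psi^2$ on it. By \eqref{E0}, the maximum of $E_0$ over $\mathcal{W}$ is attained in $\mathcal{W}_0$, and on $\mathcal{W}\setminus\mathcal{W}_0$ the function $E_0$ is smaller by a factor $e^{-c_*/\eps}$. This proves \eqref{window} and the lemma.
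\end{proof}

\begin{thebibliography}{99}

\bibitem{CL} C. Chicone and Y. Latushkin, \emph{Evolution Semigroups in Dynamical Systems and Differential Equations}, Amer. Math. Soc., 1999.

\bibitem{CF} R. Coifman and C. Fefferman, Weighted norm inequalities for maximal functions and singular integrals, \emph{Studia Math.} 51 (1974), 241--250.

\bibitem{CRW} R. Coifman, R. Rochberg and G. Weiss, Factorization theorems for Hardy spaces in several variables, \emph{Ann. of Math.} 103 (1976), 611--635.

\bibitem{Cox} G. Cox, The $L^2$ essential spectrum of the 2D Euler operator, arXiv:1310.0704.

\bibitem{FV} S. Friedlander and M. Vishik, Instability criteria for the flow of an inviscid incompressible fluid, \emph{Phys. Rev. Lett.} 66 (1991), 2204--2206.

\bibitem{GS} C. G\'erard and J. Sj\"ostrand, Semiclassical resonances generated by a closed trajectory of hyperbolic type, \emph{Comm. Math. Phys.} 108 (1987), 391--421.

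\bibitem{G} P. G\'erard, Microlocal defect measures, \emph{Comm. Partial Differential Equations} 16 (1991), 1761--1794.

\bibitem{K} T. Kato, \emph{Perturbation Theory for Linear Operators}, Springer, 1976.

\bibitem{LV} Y. Latushkin and M. Vishik, Linear stability in an ideal incompressible fluid, \emph{Comm. Math. Phys.} 233 (2003), 439--461.

\bibitem{LH} A. Lifschitz and E. Hameiri, Local stability conditions in fluid dynamics, \emph{Phys. Fluids A} 3 (1991), 2644--2651.

\bibitem{R} M. Renardy, On the linear stability of hyperbolic PDEs and viscoelastic flows, \emph{Z. Angew. Math. Phys.} 45 (1994), 854--865.

\bibitem{SS} R. Sacker and G. Sell, Existence of dichotomies and invariant splittings for linear differential systems III, \emph{J. Differential Equations} 22 (1976), 497--522; A spectral theory for linear differential systems, ibid. 27 (1978), 320--358.

\bibitem{S06} R. Shvydkoy, The essential spectrum of advective equations, \emph{Comm. Math. Phys.} 265 (2006), 507--545.

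\bibitem{S10} R. Shvydkoy, Continuous spectrum of the 3D Euler equation is a solid annulus, \emph{C. R. Math. Acad. Sci. Paris} 348 (2010), 897--900.

\bibitem{SL1} R. Shvydkoy and Y. Latushkin, Essential spectrum of the linearized 2D Euler equation and Lyapunov-Oseledets exponents, arXiv:math-ph/0306026.

\bibitem{SL2} R. Shvydkoy and Y. Latushkin, The essential spectrum of the linearized 2D Euler operator is a vertical band, arXiv:math-ph/0306027.

\bibitem{SL3} R. Shvydkoy and Y. Latushkin, Operator algebras and the Fredholm spectrum of advective equations of linear hydrodynamics, \emph{J. Funct. Anal.} 257 (2009), 3309--3328.

\bibitem{V} M. Vishik, Spectrum of small oscillations of an ideal fluid and Lyapunov exponents, \emph{J. Math. Pures Appl.} 75 (1996), 531--557.

\bibitem{Y} J. Yorke, Periods of periodic solutions and the Lipschitz constant, \emph{Proc. Amer. Math. Soc.} 22 (1969), 509--512.

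\end{thebibliography}

\end{document}
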